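# Fourier's law for anharmonic crystals with self-consistent reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the pinned anharmonic crystal with self-consistent Langevin reservoirs studied by Bonetto, Lebowitz, Lukkarinen and Olla. In every dimension, we prove that the self-consistent temperatures are bounded uniformly in the length $N$ and that the current is of exact order $1/N$. For all chains in their class, and for convex crystals in every dimension, we prove Fourier's law with the Green–Kubo conductivity, identify the limiting temperature profile, and prove local equilibrium. There is no smallness condition on the anharmonicity, the coupling or the temperature difference. The proof compares the crystal locally with an equilibrium dynamics. The smallness that this comparison requires is deduced from the entropy production.

## 1. Introduction

### The model

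Let $\Lambda=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$, with $N\ge3$, unit vectors $e_i$ and graph distance $|x-y|$. Site $x$ carries $z_x=(q_x,p_x)\in\mathbb R^2$, and $q=0$ outside $\Lambda$. The local energies and the potential $U$ are given by
$$\mathcal E_x=\frac{p_x^2}2+W(q_x)+\frac12\sum_{i=1}^d\big[V(q_{x+e_i}-q_x)+V(q_x-q_{x-e_i})\big],\qquad \sum_{x\in\Lambda}\mathcal E_x=\frac{|p|^2}2+U(q).$$
Throughout we assume:

**(A)** $V$ and $W$ are smooth, $V''$ and $W''$ are bounded, and $V'',W''\ge c_0>0$ outside some interval $[-R,R]$.

This contains the class of [BLLO], where $V''$ and $W''$ have positive limits at infinity. Both potentials may be non-convex.

Fix $\gamma>0$ and write $U_x=\partial_{q_x}U$. A *profile* is a vector $(T_1,\dots,T_N)$ of positive temperatures, one for each layer $\{x_1=k\}$. We index such layer quantities by $x$ or by $k=x_1$, as convenient. The dynamics is
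$$dq_x=p_x\,dt,\qquad dp_x=-U_x\,dt-\gamma p_x\,dt+\sqrt{2\gamma T_x}\,dw_x .\tag{1}$$
It has a unique invariant law $\mu$, with a smooth density $\rho$ ([MSH, §3], [BLLO, §2]). By uniqueness, $\mu$ is invariant under transverse translations. The generator $L$ satisfies
$$L\mathcal E_x=\sum_i(j_{x-e_i,x}-j_{x,x+e_i})+\gamma(T_x-p_x^2),\tag{2}$$
where $j_{x,y}=-\frac12(p_x+p_y)V'(q_y-q_x)$ if $x,y\in\Lambda$, and $j_{x,y}=0$ otherwise. Put $j_x=j_{x,x+e_1}$ and $\Theta_x=\mu(p_x^2)$.

Given $T_L>T_R>0$, put $\Delta=T_L-T_R$. A profile is **self-consistent** if
$$T_1=T_L,\qquad T_N=T_R,\qquad T_k=\Theta_k\quad(1<k<N).$$
The inner reservoirs then exchange no energy with the crystal on average. By (2), the current $J=\mu(j_x)$ is the same for all $x$ with $x_1<N$, and
$$J=\gamma(T_L-\Theta_1)=\gamma(\Theta_N-T_R).\tag{3}$$

### Previous results

The model goes back to Bolsterli, Rich and Visscher [BRV]. Bonetto, Lebowitz and Lukkarinen [BLL] proved Fourier's law and local equilibrium for harmonic $V$ and $W$.

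For anharmonic potentials, the strongest rigorous results I know are those of Bonetto, Lebowitz, Lukkarinen and Olla [BLLO]. They construct self-consistent profiles. They show that the linear-response conductivity $\kappa_N^{\rm sc}(\theta)=\lim_{\Delta\to0}NJ/\Delta$, taken at $T_{L,R}=\theta\pm\Delta/2$, is bounded in $N$. They also show that the infinite-volume Green–Kubo conductivity $\kappa(\theta)$ is finite. They leave the following open:

1. Are the self-consistent temperatures bounded uniformly in $N$? Their bound $J=O(1/N)$ is conditional on this, which they call "clearly" correct but could not prove.
2. Does $\kappa_N^{\rm sc}$ converge to $\kappa$, and is the first-order profile asymptotically linear? They conjecture both.
3. Does Fourier's law hold at fixed $T_L\ne T_R$?

Other anharmonic derivations use first-order perturbation theory [PF] or a closure approximation [BK]. Recent work on related models treats harmonic interactions [KOS], or functional inequalities for anharmonicity of order $N^{-3}$ [Lu].

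### New results

**Theorem 1.** Assume (A), let $d\ge1$, and let $\mathcal K\subset(0,\infty)$ be a compact interval. There are $c,C>0$ such that, for all $N$ and all $T_R<T_L$ in $\mathcal K$, self-consistent profiles exist and every one of them satisfies
$$\max_kT_k\le C,\qquad c\,\frac\Delta N\le J\le C\,\frac\Delta N .$$

For $B\subset\Lambda$, the *system in $B$* has Hamiltonian $\sum_{x\in B}\mathcal E_x$, with $z=0$ outside $B$. At constant temperature $\theta$, denote its semigroup by $P^B_t$ and its Gibbs measure by $\nu^B_\theta$. We omit $B$ when $B=\Lambda$.

Say that **(LS)** holds on an open interval $I\subset(0,\infty)$ if the measures $\nu_\theta^B$ satisfy the logarithmic Sobolev inequality (LSI) $\mathrm{Ent}_\nu(g^2)\le C\nu(|\nabla g|^2)$, uniformly in $N$, in $B$, and in $\theta$ in compact subsets of $I$.

**Theorem 2.** Assume (A), and (LS) on $I$. For $\theta\in I$ and $n\in\mathbb Z^d$, the limit $\mathcal C_\theta(n,t)$ of $\nu_\theta(j_{x+n}P_tj_x)$ as $\min(x_1,N-x_1)\to\infty$ exists. The Green–Kubo formula
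$$\kappa(\theta)=\frac1{\theta^2}\sum_{n\in\mathbb Z^d}\int_0^\infty\mathcal C_\theta(n,t)\,dt$$
converges absolutely, and $\kappa$ is continuous and strictly positive.

Let $\Phi'=\kappa$, and let $\mathcal K\subset I$ be a compact interval. There is a sequence $\varepsilon_N\to0$ such that, for all large $N$, all $T_R<T_L$ in $\mathcal K$ and every self-consistent profile:

**(a)** $\displaystyle\Big|NJ-\int_{T_R}^{T_L}\kappa(\theta)\,d\theta\Big|\le\varepsilon_N\Delta$.

**(b)** $\displaystyle\max_k\Big|\Phi(T_k)-\Big(1-\frac kN\Big)\Phi(T_L)-\frac kN\Phi(T_R)\Big|\le\varepsilon_N\Delta$.

**(c)** Let $f$ be a fixed $C^1$ function of finitely many coordinates, with $f$ and $\nabla f$ polynomially bounded, and let $f_x$ be its translate to $x$. Then $|\mu(f_x)-\nu_{T_x}(f_x)|\le C_f\Delta N^{-1/2}$.

**Proposition 3.** Under (A), (LS) holds on $(0,\infty)$ if $d=1$. It also holds on $(0,\infty)$ in every dimension if $V''\ge0$ and $\inf W''>0$.

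Theorem 2 is therefore unconditional in these two cases. The profile converges uniformly to the solution of
$$(\kappa(T)T')'=0,\qquad T(0)=T_L,\quad T(1)=T_R,$$
and $NJ\to-\kappa(T)T'$. This is Fourier's law. Since the errors are proportional to $\Delta$, we may also let $\Delta\to0$ first. This gives $\kappa_N^{\rm sc}(\theta)\to\kappa(\theta)$, and shows that the first-order profile is $\frac12-\frac kN+o(1)$ uniformly in $k$.

Thus question 1 is settled in every dimension, and questions 2 and 3 are settled for all chains and for convex crystals. For non-convex crystals with $d\ge2$, where phase transitions can occur, Theorem 2 needs (LS). I do not prove uniqueness of the profile at finite $N$, and I do not treat unbounded second derivatives or the limit $\gamma\to0$.

### Method

The self-consistent crystal is a stationary non-linear Markov process, since its noise depends on its own law. Monmarché [M1] studies non-linear processes by balancing two mechanisms. Two copies *merge* under a linear reference dynamics, and they *split* at a rate bounded by the mismatch of their coefficients. Counting discrepancies site by site makes the estimates independent of the system size. The method needs the mismatch to be small.

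Our argument resembles this balance. Near a site $x$, we take as reference the equilibrium dynamics at temperature $T_x$. Section 4 shows that it erases a discrepancy exponentially fast, uniformly in $N$. Section 5 shows that site $y$ creates discrepancies at rate $|T_y-T_x|$. We write this step in Duhamel form, as in [CY]. Section 3 proves that the mismatch is small, using a localized form of the second law.

## 2. Moments and entropy production

Constants $c,C$ may depend on $d,V,W,\gamma,\mathcal K$ and on indicated parameters. They never depend on $N$, $B$, $x$, the profile, or the choice of $T_L,T_R$ in $\mathcal K$. We write $\|\cdot\|$ for the $L^2(\mu)$ norm, and
$$\beta_x=1/T_x,\qquad \tau_x=1+T_x,\qquad r_x=q_{x+e_1}-q_x.$$

**Lemma 4.** There is $\delta_0>0$ with the following property. For any profile, any $B\ni x$ and any integer $m\ge1$, the solution of (1) in $B$ started from $z$ satisfies
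$$\mathbb E|Z_x(t)|^{2m}\le C_m\Big(\sum_ye^{-\delta_0|x-y|}\big(e^{-c_mt}|z_y|^2+\tau_y\big)\Big)^m .$$
The invariant law satisfies the same bound without the terms $|z_y|^2$.

*Proof.* Add constants so that $V,W\ge0$. Put $\omega_y=e^{-\delta_0|x-y|}$, $M=\sum_{y\in B}\omega_y\tau_y$, and
$$Y=\sum_{y\in B}\omega_y\big(1+\mathcal E_y+\epsilon p_yq_y+\epsilon\gamma q_y^2/2\big).$$
For small $\epsilon<\gamma/2$, $Y$ is comparable to $\sum\omega_y(1+|z_y|^2)$, uniformly in $\delta_0\le1$.

We have $L(p_yq_y+\gamma q_y^2/2)=p_y^2-q_yU_y$. Also $qW'(q)\ge cq^2-C$ and $rV'(r)\ge-C$. Neighbouring weights differ by at most $C\delta_0\omega_y$. Using (2) and summing by parts, we get
$$LY\le-cY+C\delta_0Y+CM.$$
Fix $\delta_0$ small. Since $\sum_yT_y(\partial_{p_y}Y)^2\le CMY$, Young's inequality gives $LY^m\le-c_mY^m+C_mM^m$. Gronwall's lemma proves the first claim, and letting $t\to\infty$ proves the second. ∎

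In particular, a cutoff argument gives $\mu(Lf)=0$ for smooth $f$ such that $f$, $\nabla_pf$ and $Lf$ are polynomially bounded. Taking $f=V(r_x)$ shows that
$$\mu(j_x)=-\mu\big(p_xV'(r_x)\big)\qquad(x_1<N).\tag{4}$$

Define
$$\xi_x=\partial_{p_x}\log\rho+p_x/T_x,\qquad s_x=T_x\|\xi_x\|^2,\qquad S=\sum_{k=1}^Ns_k .$$

**Lemma 5.** For every profile,
$$S=\sum_{k=1}^N(\Theta_k/T_k-1).\tag{5}$$
For a self-consistent profile and $x_1=k<N$,
$$J\,(1/T_L-\beta_k)\le\|V'(r_x)\|\sqrt{s_k/T_k}.\tag{6}$$

Identity (5) is the usual entropy balance. Inequality (6) is the second law for the part of the crystal to the left of a cut.

*Proof.* Let $A=\{x:x_1\le k\}$, with $1\le k\le N$, and let $\rho_A$ be the marginal density of $z_A$. Put $b_x=\mu(V'(r_x)\mid z_A)$ if $x_1=k<N$, and $b_x=0$ otherwise. In the sense of distributions,
$$\operatorname{div}(X\rho_A)+\sum_{x\in A}\partial_{p_x}(b_x\rho_A)=\gamma\sum_{x\in A}T_x\partial_{p_x}^2\rho_A,$$
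where $X$ is a globally Lipschitz field with $\operatorname{div}X=-\gamma|A|$.

Let a superscript $\epsilon$ denote convolution with a compactly supported mollifier, and put $\varrho=\rho_A^\epsilon$. The DiPerna–Lions commutator lemma [DL] gives $\operatorname{div}(X\rho_A)^\epsilon-\operatorname{div}(X\varrho)\to0$ in $L^1$.

Take $\eta\in C_c(0,\infty)$ with $0\le\eta\le1$. Define $\phi$ by $\phi(0)=\phi'(0)=0$ and $\phi''(v)=\eta(v)/v$. Multiply the mollified equation by the bounded function $\phi'(\varrho)$ and integrate:
$$\gamma\sum_{x\in A}T_x\int\eta(\varrho)\frac{|\partial_{p_x}\varrho|^2}{\varrho}=\gamma|A|\int\Big(\int_0^{\varrho}\eta\Big)+\sum_{x\in A}\int\eta(\varrho)\frac{(b_x\rho_A)^\epsilon\,\partial_{p_x}\varrho}{\varrho}+o(1).$$

For $k=N$, Fatou's lemma shows that $\int|\partial_{p_x}\rho|^2/\rho<\infty$. Hence, for every $k$, we have $\partial_{p_x}\rho_A=\rho_A\,\mu(\partial_{p_x}\log\rho\mid z_A)$. By Cauchy–Schwarz,
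$$|\partial_{p_x}\varrho|^2/\varrho\le(|\partial_{p_x}\rho_A|^2/\rho_A)^\epsilon,\qquad |(b_x\rho_A)^\epsilon|^2/\varrho\le(b_x^2\rho_A)^\epsilon,$$
and these majorants converge in $L^1$. We may therefore let $\epsilon\to0$ and then $\eta\uparrow1$. This gives
$$\gamma\sum_{x\in A}T_x\int\frac{|\partial_{p_x}\rho_A|^2}{\rho_A}=\gamma|A|+\sum_{x\in A}\mu\big(b_x(\xi_x-\beta_xp_x)\big).$$
Expanding the square shows that
$$T_x\int|\partial_{p_x}\rho_A|^2/\rho_A=T_x\|\mu(\xi_x\mid z_A)\|^2+2-\Theta_x/T_x .$$
For $k=N$ we obtain (5). For $k<N$, drop the squared norm, divide by $N^{d-1}$, and use (3) and (4). The result is $J/T_L\le\mu(b_x\xi_x)+\beta_kJ$, which implies (6). ∎

For $G\in C^1$ with $G$ and $\nabla_pG$ polynomially bounded, integration by parts gives
$$\mu(p_xG)=T_x\mu(\partial_{p_x}G)+T_x\mu(\xi_xG).\tag{7}$$
For a self-consistent profile, (3), (4), (5) and (7) yield
$$\gamma S=J\Big(\frac1{T_R}-\frac1{T_L}\Big),\qquad 0\le J\le\gamma T_L,\qquad J\le\sqrt{T_xs_x}\,\|V'(r_x)\|\quad(x_1<N).\tag{8}$$
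In particular $S\le C$, and $\Theta_k\le C\tau_k$ for all $k$, including $k=1$ and $k=N$.

## 3. Proof of Theorem 1

In the next two lemmas the profile is arbitrary, $x$ and $y=x\pm e_1$ lie in $\Lambda$, and $r$ is the stretch of the bond between them.

**Lemma 6.** Let $\zeta$ be a standard Gaussian variable.

(i) For every $R'>0$, $\mu(|r|\le R')\le\mathbb P(|\zeta|\le CR'/\sqrt{T_x})$.

(ii) There is a constant $T_*\ge1$ such that $T_x\ge T_*$ implies $\mu(V''(r))\ge c_0/2$ and $\Theta_y\ge cT_x$.

*Proof.* Run the stationary process on $[0,t]$, where $t\le1$ will be a small constant. Write $w_x(s)$ as $s\zeta/\sqrt t$ plus an independent Brownian bridge. Put $\sigma=\sqrt{2\gamma T_x/t}$. The derivative $(Q,P)=\partial_\zeta(q,p)$ starts from $0$ and solves
$$\dot Q=P,\qquad \dot P=-\nabla^2U(q)Q-\gamma P+\sigma\mathbf 1_{\{x\}} .$$
The matrix $\nabla^2U$ is uniformly bounded on $\ell^\infty$. So, with deterministic error bounds,
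$$Q(s)=\frac{\sigma s^2}2\mathbf 1_{\{x\}}+O(\sigma s^3),\qquad P_y(t)=\frac\sigma2\int_0^ts^2\,V''(r(s))\,ds+O(\sigma t^4).$$
Fix $t$ so small that $|Q_x(t)-Q_y(t)|\ge\sigma t^2/4$ and that the last error is at most $c_0\sigma t^3/24$.

Given all the other randomness, $r(t)$ is then monotone in $\zeta$, with slope at least $c\sqrt{T_x}$ in absolute value. Among intervals of a given length, the centred one has the largest Gaussian measure. This proves (i).

By (i) and (A), $\mu(V''(r))\ge c_0/2$ once $T_x$ is large. Gaussian integration by parts and stationarity then give
$$\sqrt{\Theta_y}\ge\mathbb E[\zeta p_y(t)]=\mathbb E[P_y(t)]\ge c_0\sigma t^3/24=c\sqrt{T_x}.\qquad∎$$

Put $D_x=T_x\partial_{q_x}-U_x$ and $\mathcal G=p\cdot\nabla_q-\gamma$. The next lemma bounds temperature differences by entropy production. It is a quantitative relative of the arguments used to classify stationary states in [FFL].

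**Lemma 7.** If $\psi=\psi(r)$ is smooth and bounded with bounded derivatives, then
$$|T_x-T_y|\,\big|\mu(V''(r)\psi)\big|\le\sqrt{T_xs_x}\,\|\mathcal GD_y\psi\|+\sqrt{T_ys_y}\,\|\mathcal GD_x\psi\| .$$

*Proof.* Let $\varphi(q)$ be smooth, with $\varphi$ and $\nabla\varphi$ polynomially bounded. The identity $\mu(L(p_x\varphi))=0$ reads
$$\mu(U_x\varphi)=\mu(p_x\,\mathcal G\varphi).\tag{9}$$
By (7), $\mu(D_x\varphi)=-T_x\mu(\xi_x\mathcal G\varphi)$, so $|\mu(D_x\varphi)|\le\sqrt{T_xs_x}\|\mathcal G\varphi\|$. Apply this to both terms on the left of
$$D_xD_y\psi-D_yD_x\psi=(T_x-T_y)V''(r)\psi .\qquad∎$$

Now fix a self-consistent profile.

**Step 1: the temperature grows subexponentially.** Lemma 6(ii) and $\Theta_k\le C\tau_k$ give $c\le\tau_{k+1}/\tau_k\le C$. Hence $\|p\cdot\nabla_qU_x\|\le C\sqrt{\tau_x}$. By (9) with $\varphi=U_x$,
$$\|U_x\|^2\le C\tau_x+C\sqrt{\tau_x}\,\|U_x\|.$$
It follows that $\|\mathcal GU_x\|\le C\sqrt{\tau_x}$.

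If $\max(T_k,T_{k+1})\ge T_*$, Lemma 6(ii) and Lemma 7 with $\psi=1$ give $|T_{k+1}-T_k|\le C\tau_k(\sqrt{s_k}+\sqrt{s_{k+1}})$. So $\hat T_k=\max(T_k,T_*)$ satisfies
$$|\log\hat T_{k+1}-\log\hat T_k|\le C(\sqrt{s_k}+\sqrt{s_{k+1}})\qquad(1\le k<N).\tag{10}$$
Since $S\le C$, we get $\tau_l\le C\tau_ke^{C\sqrt{|k-l|}}$. Lemma 4 now gives $\|V'(r_x)\|\le C\sqrt{\tau_x}$.

**Step 2: the current is $O(\Delta/N)$.** We claim that $J\le C\sqrt{s_k}$ for every $k<N$. If $T_k\le2T_L$, this follows from (8). If $T_k>2T_L$, then (6) gives
$$J/(2T_L)\le C\sqrt{\tau_ks_k/T_k}\le C\sqrt{s_k}.$$
Squaring and summing gives $(N-1)J^2\le CS\le CJ\Delta$. Therefore
$$J\le C\Delta/N,\qquad S\le C\Delta^2/N .\tag{11}$$

**Step 3: the profile is bounded.** By (10) and (11), the total variation of $\log\hat T$ is at most $C\sqrt{NS}\le C$. Hence $\max_kT_k\le C$. By Lemma 4, $\mu(|z_x|^{2m})\le C_m$ for all $x$ and $m$.

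**Step 4: gradients and lower bounds.** Put
$$T_-=\min\mathcal K,\qquad T^\flat_k=\max(T_k,T_-/2),\qquad g_k=T^\flat_{k+1}-T^\flat_k,$$
with $g_k=0$ unless $1\le k<N$. Take a smooth $\psi$ with values in $[0,1]$, equal to $0$ on $[-R,R]$ and to $1$ outside $[-2R,2R]$.

If $g_k\ne0$, one of $T_k,T_{k+1}$ exceeds $T_-/2$. Lemma 6(i) then gives $\mu(V''(r)\psi)\ge c_0\,\mu(|r|>2R)\ge c$. By Lemma 7 and Step 3, $|g_k|\le C(\sqrt{s_k}+\sqrt{s_{k+1}})$. Hence
$$\sum_kg_k^2\le CS\le C\Delta^2/N,\qquad\sum_k|g_k|\le C\Delta .\tag{12}$$
Since $\sum_kg_k=-\Delta$, we also have $\Delta^2\le CNS\le CNJ\Delta$. This proves $J\ge c\Delta/N$. Finally, (8) gives $J^2\le CT_kS\le CT_kJ\Delta$ for $k<N$, so
$$\min_kT_k\ge c/N .\tag{13}$$

**Step 5: existence.** The construction in [BLLO] assumes uniqueness of the invariant law when some temperatures vanish. The following argument avoids that assumption.

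Fix $N$. Regard $\Psi=(\Theta_k-T_k)_{1<k<N}$ as a vector field in the variables $(\beta_k)_{1<k<N}\in(0,\infty)^{N-2}$. It is continuous in these variables and in $T_1$, by Lemma 4 and uniqueness of $\mu$.

First take $T_1=T_N=T_R$, and let $\beta^0=1/T_R$. Summing (2) gives $\sum_{k=1}^N(\Theta_k-T_k)=0$. So (5) becomes
$$\sum_{1<k<N}\Psi_k\,(\beta_k-\beta^0)=S\ge0 .$$
At a zero of $\Psi$ we have $S=0$, and the profile is constant by Lemma 7 with the $\psi$ of Step 4. The linear homotopy from $\Psi$ to $\beta-\beta^0$ therefore shows that $\Psi$ has Brouwer degree one on any relatively compact open box around the constant profile.

Now increase $T_1$ from $T_R$ to $T_L$. By Step 3 and (13), all zeros stay in a fixed compact subset of $(0,\infty)^{N-2}$. The degree on a large box remains one, so a zero exists. This proves Theorem 1. ∎

## 4. Merging for the equilibrium dynamics

In Sections 4–6 we assume (LS) on $I$ and take $\mathcal K\subset I$. In this section the temperature is a constant $\theta\in\mathcal K$, and we write $\nu^B=\nu^B_\theta$.

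We use entropic hypocoercivity, due to Villani [Vi], in the dimension-free form of [M2, Theorem 10]. Its application to the Langevin generator is written out in [GM, proof of Theorem 1]. The statement is as follows.

> Suppose that the potential is smooth with bounded derivatives of all orders $\ge2$, and that the Gibbs measure $\nu$ satisfies an LSI. Then every initial law $\lambda$ satisfies $\mathrm{Ent}(\lambda P_t\mid\nu)\le Ce^{-ct}\,\mathrm{Ent}(\lambda\mid\nu)$. The constants depend only on $\gamma$, $\mathcal K$, the LSI constant and the supremum of the operator norm of the Hessian.

Mollifying $V$ and $W$ with an even kernel changes $V,V',W,W'$ by $o(1)$ uniformly, and preserves (A). For fixed $B$, it changes the LSI constant by a factor $1+o(1)$. So in proving (15) below, and in Section 7, we may assume that all higher derivatives are bounded and then pass to the limit.

**Lemma 8.** Uniformly in $B$, if $G\in C^1$ and $G,\nabla G$ are polynomially bounded, then
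$$|\nabla P_1^BG|\le C\,(P_1^BG^2)^{1/2}.\tag{14}$$
Moreover, for all $t\ge0$,
$$\|\delta_zP_t^B-\nu^B\|_{TV}\le Ce^{-ct}\big(|z_B|^2+|B|\big)^{1/2}.\tag{15}$$

*Proof.* We merge two copies by a change of measure, as in [GW]. Given $z,z'$, let $h$ be the cubic path with $(h,\dot h)(0)=z'-z$ and $(h,\dot h)(1)=0$. If $Z=(q,p)$ solves (1) from $z$, then $Z+(h,\dot h)$ solves (1) from $z'$ with the additional force
$$\ddot h+\gamma\dot h+\nabla U(q+h)-\nabla U(q).$$
This force has norm at most $C|z-z'|$. Girsanov's theorem gives a density $\mathcal R$ with
$$P_1^BG(z')=\mathbb E[\mathcal R\,G(Z(1))],\qquad\mathbb E\mathcal R^2\le e^{C|z-z'|^2}.$$
Cauchy–Schwarz and the limit $z'\to z$ give (14).

We also get $\mathrm{Ent}(\delta_{z'}P_1^B\mid\delta_zP_1^B)\le\log\mathbb E\mathcal R^2\le C|z-z'|^2$. Average over $z\sim\nu^B$, using convexity and Lemma 4. This gives $\mathrm{Ent}(\delta_{z'}P_1^B\mid\nu^B)\le C(|z'_B|^2+|B|)$. Hypocoercivity and Pinsker's inequality prove (15) for $t\ge1$. For $t\le1$ it is trivial. ∎

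We now remove the dependence on the volume, using finite speed of propagation as in [Z]. For an integer $m\ge1$, let
$$\mathcal W_{x,m}(z)=1+\sum_y(1+|x-y|)^{-d-1}|z_y|^{2m}.$$
We write $\mathcal W$ for $\mathcal W_{x,m}$, where $m$ may increase from line to line. Products of such weights are bounded by $C\mathcal W$, and $|z_y|\le(1+|x-y|)^{d+1}\mathcal W$. By Lemma 4 and Theorem 1,
$$P_t^B\mathcal W\le C\mathcal W,\qquad\nu^B(\mathcal W)\le C,\qquad\mu(\mathcal W)\le C,$$
the last bound for self-consistent profiles.

For $0<\delta\le1$, let $\mathcal Q_x(A,\delta,m)$ be the set of $C^1$ functions $f$ with
$$|f|\le A\,\mathcal W_{x,m},\qquad|\nabla_{z_y}f|\le Ae^{-\delta|x-y|}\,\mathcal W_{x,m}\quad\text{for all }y .$$

**Proposition 9.** Given $\delta,m$, there are $c,C,\delta',m'$ such that every $f\in\mathcal Q_x(A,\delta,m)$ satisfies
$$P_tf-\nu(f)\in\mathcal Q_x(CAe^{-ct},\delta',m').\tag{16}$$
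Moreover, if $B=\{y\in\Lambda:|x-y|\le\ell\}$ with $\ell\ge1$, then
$$|P_tf-P_t^Bf|\le CAe^{Ct-c\ell}\,\mathcal W,\qquad|\nu(f)-\nu^B(f)|\le CAe^{-c\ell}.\tag{17}$$

*Proof.* Take $A=1$. Drive the systems in $\Lambda$ and in $B$ with the same noise, starting from $z$ and $z\mathbf 1_B$. Put
$$D(t)=\sum_ye^{-\delta|x-y|}\,|Z_y(t)-Z_y^B(t)|,$$
and let $D_{\rm out}(t)$ be the part of this sum with $|x-y|\ge\ell$. The two systems obey the same equations at sites with $|x-y|<\ell$, so
$$D(t)\le D_{\rm out}(t)+C\int_0^tD(s)\,ds .$$
The moment bounds give $(\mathbb ED_{\rm out}(t)^2)^{1/2}\le Ce^{-\delta\ell/2}\mathcal W$. By Gronwall's lemma, $(\mathbb ED(t)^2)^{1/2}\le Ce^{Ct-\delta\ell/2}\mathcal W$. Since $\mathcal W$ is convex, $|f(Z)-f(Z^B)|\le(\mathcal W(Z)+\mathcal W(Z^B))D$. The first bound in (17) follows.

By (15), $Z^B(t)$ can be coupled with a sample of $\nu^B$ so that they differ with probability at most $C\ell^Ce^{-ct}\mathcal W$. Cauchy–Schwarz gives
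$$|P_t^Bf-\nu^B(f)|\le C\ell^Ce^{-ct}\mathcal W .$$
Take $\ell=1+\lfloor bt\rfloor$ with $b$ a large constant. Then $|P_tf-\nu^B(f)|\le Ce^{-ct}\mathcal W$. Integrating against $\nu$ proves the second bound in (17). It also gives
$$|P_tf-\nu(f)|\le Ce^{-ct}\mathcal W .$$

For $t\ge1$, apply (14) to $P_{t-1}f-\nu(f)$. This gives $|\nabla_{z_y}P_tf|\le Ce^{-ct}\mathcal W$.

On the other hand, Gronwall's lemma for the linearized equation, with weights $e^{|v-y|}$, gives $|\partial Z_v(t)/\partial z_y|\le Ce^{Ct-|v-y|}$. Hence $|\nabla_{z_y}P_tf|\le Ce^{Ct-\delta|x-y|/2}\mathcal W$ for all $t\ge0$. A geometric mean of the two gradient bounds, with small weight on the second, proves (16). ∎

### The Green–Kubo kernel

Gaussian integration by parts gives
$$\nu(j_yG)=-\tfrac\theta2\,\nu\big(V'(r_y)(\partial_{p_y}+\partial_{p_{y+e_1}})G\big)\qquad(y_1<N).$$
Hence, by (16),
$$|\nu(j_yP_tj_x)|\le Ce^{-c(t+|x-y|)}.\tag{18}$$

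Fix $n$ and $t$. Apply (17) to $j_{x+n}P_tj_x$ and to $j_x$. This gives
$$|\nu(j_{x+n}P_tj_x)-\nu^B(j_{x+n}P^B_tj_x)|\le C_{n,t}\,e^{-c\ell}.$$
When $\min(x_1,N-x_1)$ is large compared with $\ell$ and $|n|$, the second expectation does not depend on $N$ or $x$, and it is continuous in $\theta$. So the limit $\mathcal C_\theta(n,t)$ exists uniformly in $\theta\in\mathcal K$ and is continuous in $\theta$. It is the equilibrium current correlation of the infinite crystal.

By (18), the Green–Kubo formula converges absolutely. It therefore agrees with the Abel-regularized formula of [BLLO], and $\kappa$ is continuous.

For $x_1=k<N$ and $n\in\mathbb Z$, define
$$H^N_{k,n}(\theta)=\theta^{-2}\sum_{y\in\Lambda:\ y_1=k+n}\int_0^\infty\nu_\theta(j_yP_tj_x)\,dt .$$
By (18) and dominated convergence, there are continuous functions $H_n$ such that, uniformly on $\mathcal K$,
$$|H^N_{k,n}|\le Ce^{-c|n|},\qquad H^N_{k,n}\to H_n\ \text{ as }\min(k,N-k)\to\infty,\qquad\sum_nH_n=\kappa.\tag{19}$$

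## 5. Splitting and a local Fourier law

Fix a self-consistent profile with $T_R<T_L$ in $\mathcal K$, and a site $x$ such that $\theta:=T_x\in\mathcal K$. Let $L^\theta$, $P_t$ and $\nu$ refer to the constant temperature $\theta$.

For every site $y$,
$$|T_y-\theta|\le2|T_y^\flat-\theta|\le C\Delta\sqrt{\frac{|x-y|}N},\qquad \frac1{T_y}\le C(1+|x-y|),\qquad\|\xi_y\|^2\le C\,\frac{1+|x-y|}N.\tag{20}$$
The first bound follows from $\theta\ge T_-$ and (12). It shows that $T_y<T_-/2$ forces $|x-y|\ge cN$, so the second follows from (13). The third then follows from (11).

**Lemma 10.** Let $f\in\mathcal Q_x(A,\delta,m)$ and $u=\int_0^\infty(P_tf-\nu(f))\,dt$. Then
$$\mu(f)-\nu(f)=\gamma\sum_y(T_y-\theta)\,a_y,\qquad a_y=\mu\big((p_y/T_y-\xi_y)\,\partial_{p_y}u\big),\tag{21}$$
and $|a_y|\le CAe^{-c|x-y|}$. Consequently
$$|\mu(f)-\nu(f)|\le CA\Delta N^{-1/2}.\tag{22}$$

In (21), $\gamma(T_y-\theta)$ plays the role of the splitting rate at $y$. The factor $a_y$ is the total effect on $f$ of a discrepancy created there.

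*Proof.* By (16), $u\in\mathcal Q_x(CA,\delta',m')$. Integrating the backward equation in time gives $L^\theta u=\nu(f)-f$ in distributions. With $\dagger$ denoting the Lebesgue adjoint, stationarity of $\mu$ reads
$$(L^\theta)^\dagger\rho=-\gamma\sum_y(T_y-\theta)\,\partial^2_{p_y}\rho .$$
Test the equation for $u$ against $\chi(z/M)\rho(z)$, where $\chi$ is a smooth cutoff equal to $1$ near $0$, and integrate by parts once in $p_y$. The terms containing derivatives of $\chi$ vanish as $M\to\infty$. Indeed $u$ is polynomially bounded, while $\rho$ and $\partial_{p_y}\rho=(\xi_y-p_y/T_y)\rho$ integrate every polynomial. We obtain
$$\mu(f)-\nu(f)=-\gamma\sum_y(T_y-\theta)\int\partial_{p_y}u\;\partial_{p_y}\rho,$$
which is (21). The two bounds follow from (20), Cauchy–Schwarz and $\|\partial_{p_y}u\|\le CAe^{-\delta'|x-y|}$. ∎

**Proposition 11.** There is $\alpha>0$ such that, for every $k<N$ with $T_k\in\mathcal K$,
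$$\Big|J+\sum_nH^N_{k,n}(T_k)\,g_{k+n}\Big|\le CN^{-\alpha}\sum_ne^{-c|n|}\,|g_{k+n}| .\tag{23}$$

*Proof.* Take $x_1=k$ and apply Lemma 10 to $f=j_x$, for which $\nu(f)=0$ and $\mu(f)=J$. We compare $a_y$ with its equilibrium value
$$a_y^0=\theta^{-1}\nu(p_y\partial_{p_y}u)=\theta^{-2}\nu\big((p_y^2-\theta)u\big).$$
Both are $O(e^{-c|x-y|})$. By (7) with $G=p_yu$,
$$a_y=T_y^{-2}\mu\big((p_y^2-T_y)u\big)-\mu\big(\xi_y(\partial_{p_y}u+p_yu/T_y)\big).$$
By (20), dropping the last term and replacing $T_y$ by $\theta$ costs at most $Ce^{C|x-y|}N^{-1/2}$.

The function $(p_y^2-\theta)u$ lies in $\mathcal Q_x(Ce^{C|x-y|},\delta',m'')$ for a fixed $m''$. By (22), replacing $\mu$ by $\nu$ has the same cost. Thus, after decreasing $c$,
$$|a_y-a_y^0|\le C\min\big(e^{C|x-y|}N^{-1/2},\,e^{-2c|x-y|}\big)\le CN^{-\alpha}e^{-c|x-y|}.$$

Next, $T_y\ne T_y^\flat$ only if $|x-y|\ge cN$, and in that case $|T_y-T_y^\flat|\le|T_y^\flat-\theta|$. Therefore (21) gives
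$$J=\gamma\sum_y(T_y^\flat-\theta)\,a_y^0+O\Big(N^{-\alpha}\sum_ye^{-c|x-y|}\,|T^\flat_y-\theta|\Big).\tag{24}$$
Writing $T_y^\flat-\theta$ as a sum of increments $g_i$ bounds this error by the right side of (23).

To identify the main term, let $E=\sum_y(T_y^\flat-\theta)\mathcal E_y$. The adjoint $L^*$ of $L^\theta$ in $L^2(\nu)$ is obtained by reversing the sign of the Hamiltonian part. By (2),
$$L^*E=-\sum_yg_{y_1}j_y-\gamma\sum_y(T_y^\flat-\theta)(p_y^2-\theta).$$
Since $E$ is even in $p$ and $j_x$ is odd, $\nu(uL^*E)=-\nu(Ej_x)=0$. Hence
$$\gamma\sum_y(T_y^\flat-\theta)\,a_y^0=-\theta^{-2}\sum_yg_{y_1}\,\nu(j_yu)=-\sum_nH^N_{k,n}(\theta)\,g_{k+n}.$$
Inserting this in (24) proves (23). ∎

## 6. Proof of Theorem 2

**Step 1: summing the local law.** We claim that there is $\varepsilon_N\to0$, depending on $\mathcal K$ but not on $T_L$, $T_R$ or the profile, such that
$$|\Phi(T_l)-\Phi(T_k)+(l-k)J|\le\varepsilon_N\Delta\qquad\text{whenever }k\le l\text{ and }T_k,\dots,T_l\in\mathcal K.\tag{25}$$

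Sum (23) over the layers $k\le i<l$ and use (12):
$$(l-k)J=-\sum_{i=k}^{l-1}\sum_nH^N_{i,n}(T_i)\,g_{i+n}+O(N^{-\alpha}\Delta).$$
Fix integers $n_1>n_0\ge1$. By (12) and (19), the terms with $|n|>n_0$ contribute $O(e^{-cn_0}\Delta)$. The layers $i$ within distance $n_1$ of $k$ or $l$ contribute $O(n_1\Delta N^{-1/2})$.

In the remaining terms, $k\le i+n<l$ and $|T_{i+n}-T_i|\le C\sqrt{n_0/N}$. By (19) and uniform continuity, we may replace $H^N_{i,n}(T_i)$ by $H_n(T_{i+n})$. The total cost is $o(1)\Delta$, as $N\to\infty$ and then $n_1\to\infty$.

Now shift the index and restore the omitted terms, with errors of the same two kinds as above. The double sum becomes
$$\sum_{i=k}^{l-1}\kappa(T_i)(T_{i+1}-T_i).$$
By (12) and uniform continuity of $\kappa$, this equals $\Phi(T_l)-\Phi(T_k)+o(1)\Delta$. Letting $N$, then $n_1$, then $n_0$ tend to infinity proves (25).

**Step 2: $\kappa$ is positive.** Let $\theta\in I$, and choose $\mathcal K\subset I$ with $\theta$ in its interior. Take $T_R=\theta$ and $T_L=\theta+\Delta$. Self-consistent profiles exist by Theorem 1. By (20), applied at a site of the last layer, they satisfy $|T_k-\theta|\le C\Delta$. So they stay in $\mathcal K$ when $\Delta$ is small.

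Apply (25) with $k=1$ and $l=N$, use $J\ge c\Delta/N$, and let $N\to\infty$. We get $\int_\theta^{\theta+\Delta}\kappa\ge c\Delta$. Letting $\Delta\to0$ gives $\kappa(\theta)\ge c>0$.

**Step 3: the profile stays in range.** Let $\mathcal K$ be as in the theorem. Choose $\eta>0$ so that the closed $2\eta$-neighbourhood $\mathcal K'$ of $\mathcal K$ lies in $I$. We use the preceding estimates with $\mathcal K'$ in place of $\mathcal K$. By (20), consecutive temperatures differ by $O(N^{-1/2})$ whenever one of them lies in $\mathcal K'$.

Suppose that the profile leaves $[T_R-\eta,T_L+\eta]$. It starts at $T_L$ and ends at $T_R$, so it must cross $[T_L,T_L+\eta]$ or $[T_R-\eta,T_R]$ upwards. For large $N$, this gives $k<l$ with $T_k,\dots,T_l\in\mathcal K'$ and
$$\Phi(T_l)-\Phi(T_k)\ge\eta\min_{\mathcal K'}\kappa>0.$$
Since $J\ge0$, this contradicts (25) for large $N$.

The whole profile therefore lies in $\mathcal K'$ for large $N$. Then (25) with $k=1$ and $l=N$, together with $J\le C\Delta/N$, gives (a). Taking $k=1$ and arbitrary $l$ gives (b). Finally, (22) gives (c). ∎

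## 7. Proof of Proposition 3

The convex case is the Bakry–Émery criterion. For $d=1$, results of this type for bilinear interactions go back to Zegarliński [Z]. We give a proof for the whole class (A).

Besides tensorization and the Bakry–Émery and Holley–Stroock criteria, we use two criteria of Otto and Reznikoff [OR] for a probability density proportional to $e^{-H}$.

* **(OR1)** Suppose that the one-site conditional laws satisfy a uniform LSI. If $\sup_i\sum_{j\ne i}\|\partial_i\partial_jH\|_\infty$ is small enough in terms of that constant, then the measure satisfies an LSI with a dimension-free constant.
* **(OR2)** Split the variables into two groups. Suppose that the marginal of the first group satisfies an LSI, that the conditional laws of the second satisfy a uniform LSI, and that the mixed Hessian of $H$ is bounded in operator norm. Then the measure satisfies an LSI with a constant depending only on these three bounds.

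By tensorization it suffices to treat the positions in an interval. We absorb $\theta$ into the potentials; all constants below are uniform for $\theta$ in compact sets. The two end bonds carry $V/2$ instead of $V$. We suppress this, since the argument never uses that the bond potentials are equal.

Write $V=V_c+V_b$ and $W=W_c+W_b$, where $c\le V_c'',W_c''\le C$ and $V_b,W_b$ are smooth with compact support. To obtain this, take a smooth convex Lipschitz function whose second derivative is large on $[-R,R]$, multiply it by a sufficiently wide cutoff, and add it to $V$ or $W$.

For a segment with $n$ bonds and boundary values $q_0=a$, $q_n=b$, put
$$F_n(a,b)=-\log\int\exp\Big(-\sum_{i=0}^{n-1}V(q_{i+1}-q_i)-\sum_{i=1}^{n-1}W(q_i)\Big)\,dq_1\cdots dq_{n-1}.$$
Let $\pi_{a,b}$ be the corresponding probability measure. Define $F_n^c$ and $\pi^c_{a,b}$ in the same way from $V_c$ and $W_c$. By Prékopa's theorem, $F_n^c$ is convex.

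**Step 1: $F_n-F_n^c$ is Lipschitz, uniformly in $n$.** Run the overdamped Langevin dynamics of $\pi^c_{a,b}$ and $\pi^c_{a',b}$ from the same point and with the same noise. Their difference solves
$$\dot D_i=v_i(D_{i+1}-D_i)+v_{i-1}(D_{i-1}-D_i)-w_iD_i,\qquad D_0=a-a',\quad D_n=0,$$
with coefficients $0\le v_i\le C$ and $w_i\ge c$. If $\lambda<1$ is close to $1$, then $\lambda^i|a-a'|$ is a supersolution. Letting time go to infinity, we obtain a coupling of the two measures with $|D_i|\le\lambda^i|a-a'|$ almost surely.

Under this coupling, the sum $H_b$ of all the $V_b$ and $W_b$ terms changes by at most $C|a-a'|$. Since $F_n-F_n^c=-\log\pi^c_{a,b}(e^{-H_b})$, the claim follows in the variable $a$. The variable $b$ is treated in the same way.

Call a potential on $\mathbb R$ *admissible* if it equals $G_c+G_b$ with $G_c''\ge c$ and $|G_b'|\le C$. Its Gibbs law has two properties, with uniform constants.

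* It satisfies an LSI. Indeed, mollifying $G_b$ at a large fixed scale writes the potential as a uniformly convex function plus a bounded one.
* It satisfies $\mathbb E|q-m|^2\le C$, where $m$ minimizes $G_c$. This follows from $\mathbb E[(q-m)(G_c'+G_b')(q)]=1$.

**Step 2: $|\partial_a\partial_bF_n|\le Ce^{-cn}$ for $n\ge2$.** We use the Doeblin–Lyapunov merging argument of [HM] and [M1], with the position along the chain as time. Under $\pi_{a,b}$, the sequence $(q_i)$ is a Markov chain with kernels
$$K_i(q,dq')\propto\exp\big(-V(q'-q)-W(q')-F_{n-i-1}(q',b)\big)\,dq'.$$
By Step 1, these potentials are admissible. The minimizer $m_i(q)$ of the convex part satisfies
$$0\le m_i'=\frac{V_c''}{V_c''+W_c''+\partial_a^2F^c_{n-i-1}}\le\lambda$$
for a constant $\lambda<1$. Hence every coupling of $K_i(q,\cdot)$ and $K_i(\tilde q,\cdot)$ satisfies
$$\mathbb E|q'-\tilde q'|\le\lambda|q-\tilde q|+C_1.\tag{26}$$

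The logarithm of the ratio of these two densities is $C|q-\tilde q|$-Lipschitz. By (26), the sum of their two relative entropies is therefore bounded when $|q-\tilde q|\le R_1:=4C_1/(1-\lambda)$. The Bretagnolle–Huber inequality says that the overlap of two laws is at least $\frac12e^{-\mathrm{Ent}}$. So, for $|q-\tilde q|\le R_1$, the maximal coupling merges the two chains with probability at least some $\alpha_1>0$.

Let $\mathsf d(q,\tilde q)=\mathbf 1_{q\ne\tilde q}\,(2C_1/\alpha_1+|q-\tilde q|)$, and use the maximal coupling. For $q\ne\tilde q$, treating the cases $|q-\tilde q|\le R_1$ and $|q-\tilde q|>R_1$ separately gives
$$\mathbb E\,\mathsf d(q',\tilde q')\le\Big(1-\frac{\alpha_1}2\Big)\frac{2C_1}{\alpha_1}+\frac{1+\lambda}2\,|q-\tilde q|\le e^{-c}\,\mathsf d(q,\tilde q).$$
Hence $h(q)=\pi_{a,b}(V'(b-q_{n-1})\mid q_1=q)$ satisfies $|h(q)-h(\tilde q)|\le Ce^{-cn}(1+|q-\tilde q|)$. Since $\operatorname{Var}(q_1)\le C$,
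$$|\partial_a\partial_bF_n|=\big|\operatorname{Cov}_{\pi_{a,b}}\big(V'(q_1-a),\,h(q_1)\big)\big|\le Ce^{-cn}.$$

**Step 3: decimation.** Fix a large $\ell$. Intervals with fewer than $2\ell$ sites are covered by Bakry–Émery and Holley–Stroock. In a longer interval, mark sites so that the gaps between consecutive marks, including the two walls, have lengths in $[\ell,2\ell]$.

The marginal of the marked positions has a Hamiltonian of the form $\sum W+\sum F_n$. Its one-site potentials are admissible by Step 1, with constants independent of $\ell$. Its mixed derivatives couple only consecutive marks, and are $O(e^{-c\ell})$ by Step 2. For $\ell$ large enough, (OR1) gives a uniform LSI for this marginal.

Given the marked positions, the law is a product over blocks of fewer than $2\ell$ sites. Each block potential is uniformly convex up to a perturbation bounded by $C\ell$, so the conditional laws satisfy a uniform LSI. The mixed Hessian is bounded by (A). Now (OR2) completes the proof. ∎
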